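\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\uu}{\overline u}
\newcommand{\ul}{\underline u}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[The Lazer-McKenna conjecture]
{The Lazer-McKenna conjecture for general subcritical nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

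\begin{abstract}
We study the Ambrosetti-Prodi problem $\Delta u+g(u)=s\phi_1+h$ with
Dirichlet conditions in a smooth bounded domain of $\R^N$, $N\ge2$.
The function $g$ is continuous, has a finite slope below the first
eigenvalue at $-\infty$, and is superlinear at $+\infty$. Lazer and
McKenna conjectured that the number of solutions tends to infinity with
$s$ if $g$ does not grow too fast. This was known for particular
nonlinearities, such as powers and the planar exponential. We prove it
for every subcritical $g$ satisfying the Ambrosetti-Rabinowitz condition,
and for every eventually nondecreasing $g$ with
$g(t)=o(t^{(N+1)/(N-1)})$.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}

Let $\Omega\subset\R^N$, $N\ge2$, be a smooth bounded domain, with first
Dirichlet eigenvalue $\la_1$ and first eigenfunction $\phi_1>0$. We are
interested in the number of solutions of
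\begin{equation}\label{P}
\begin{cases}
\Delta u+g(u)=s\phi_1+h(x)&\hbox{in }\Omega,\\
u=0&\hbox{on }\partial\Omega,
\end{cases}
\end{equation}
when $s>0$ is large. Here $h\in L^\infty(\Omega)$ is fixed and
$g:\R\to\R$ is a continuous function with
\begin{equation}\label{lim}
\nu\equiv\lim_{t\to-\infty}\frac{g(t)}t\in(-\infty,\la_1),\qquad
\lim_{t\to+\infty}\frac{g(t)}t=+\infty .
\end{equation}
Solutions are understood in the weak sense, in $H^1_0(\Omega)$.

The study of \eqref{P} began with Ambrosetti and Prodi \cite{AP} and
Berger and Podolak \cite{BePo}. For convex $g$ whose slope crosses only
$\la_1$, they found exactly two solutions for large $s$. Lazer and
McKenna \cite{LM} found a third one when the slope also crosses the
second eigenvalue. They conjectured that under \eqref{lim}, if $g$ does
not grow too fast, there are as many solutions as one wishes once $s$ is
large enough. Their companion conjecture for asymptotically linear $g$
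was disproved by Dancer \cite{Da}. For piecewise linear $g$, however,
Molle and Passaseo \cite{MP1,MP2} showed that the number of solutions
tends to infinity with the slope at $+\infty$.

The superlinear conjecture has been settled for a list of model
nonlinearities. Dancer and Yan treated $g(t)=\la t+(t^+)^p$ with $p$
subcritical, for $N\ge3$ in \cite{DY2} and for $N=2$ in \cite{DY3}. The
critical power is studied in \cite{LYY,WY,Dr}, and some powers with
$\nu=-\infty$ in \cite{DY1,DS}. Del Pino and Mu\~noz \cite{DM} proved the
conjecture for $g(t)=e^t$ and $N=2$, by constructing solutions with any
given number of bubbles near the maxima of $\phi_1$. For variants with
weights and singular sources see \cite{Z} and its references. These
constructions use a Lyapunov-Schmidt reduction around a nondegenerate
solution of a limit equation, obtained from a scaling invariance of the
model. A general $g$ has no such limit equation, and we know of no earlier
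result for a general class of superlinear nonlinearities in arbitrary
domains.

We call $g$ \emph{subcritical} if, as $t\to+\infty$,
\begin{equation}\label{sub}
g(t)=o\big(t^{\frac{N+2}{N-2}}\big)\ \hbox{ for }N\ge3,\qquad
\log g(t)=o(t^2)\ \hbox{ for }N=2 .
\end{equation}
We also set
$$
G(t)=\int_0^tg,\qquad \theta=\liminf_{t\to+\infty}\frac{tg(t)}{G(t)} .
$$
The Ambrosetti-Rabinowitz condition reads $\theta>2$. Our main result
establishes the conjecture under these two standard assumptions.

\begin{teo}\label{teo1}
Assume \eqref{lim}, \eqref{sub} and $\theta>2$. For every $m\ge1$ there
is $s_m$ such that Problem \eqref{P} has at least $m$ solutions for all
$s>s_m$.
\end{teo}

Below the Brezis-Turner exponent the condition $\theta>2$ can be relaxed.

\begin{teo}\label{teo2}
The same conclusion holds if $g$ satisfies \eqref{lim},
$g(t)=o\big(t^{\frac{N+1}{N-1}}\big)$ as $t\to+\infty$, and $\theta>0$.
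The last condition holds whenever $g$ is nondecreasing for large $t$.
\end{teo}

Theorem \ref{teo1} contains the multiplicity statements of
\cite{DM,DY2,DY3}. It also covers $e^{t^2/\log t}$ in the plane,
$t^{\frac{N+2}{N-2}}/\log t$ in higher dimensions, and functions that
oscillate between different rates of growth. Theorem \ref{teo2} covers
$t\log t$. No differentiability or convexity of $g$ is needed. On the
other hand, we do not treat $\nu=-\infty$, critical growth, or the case
$\theta=0$. We locate the energies of our solutions, but we do not
describe their profiles as is done in \cite{DM}.

The proof uses only energy estimates and a parity argument. Let $E$ be
the energy needed to raise one peak above the negative solution, at the
boundary point where $|\nabla\phi_1|$ is largest. If interior peaks cost
much more than $E$, we link a family of $n$ peaks moving along
$\partial\Omega$ with a set of functions having $n$ critical peaks at
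prescribed places. Otherwise we use peaks moving in the interior, and the
estimates must be finer, since their energy may be almost independent of
their position. Which alternative occurs may depend on $s$. In both cases
we obtain a critical level for each $n$.

Several ingredients have precedents. The mod $2$ fundamental class of a
space of unordered peaks was used by Bahri and Coron \cite{BC}.
Maximizing over the positions of peaks with fixed barycenters appears in
\cite{MP1,MP2}, and is combined with degree theory in \cite{WZ}. Optimal
paths built by dilating a function, or by cutting it and inserting a flat
piece, are in the spirit of Jeanjean and Tanaka \cite{JT1,JT2}. Our limit
measures are those of Lions \cite{Li}.

Section \ref{S2} contains the linking argument and Section \ref{S3} the
definition of $E$. Sections \ref{S4} and \ref{S5} deal with the two
alternatives. Both theorems follow from the more precise Theorem
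\ref{teo3} in Section \ref{S6}.

\section{Preliminaries}\label{S2}

Until Section \ref{S6} we assume only \eqref{lim}, \eqref{sub} and
$\theta>0$, and we take $s$ large. We write
$\norm u^2=\int|\nabla u|^2$, $d=\dist(\cdot,\partial\Omega)$,
$2^*=\frac{2N}{N-2}$, and $\vee,\wedge$ for maximum and minimum. We shall
use a small parameter $\delta\in(0,\frac1{20})$. Constants $C,c>0$ are
independent of $s$ and $\delta$, while $O(\cdot)$ and $o(\cdot)$ refer to
$s\to+\infty$ with all other parameters fixed. Cut-off functions are
smooth, with values in $[0,1]$.

Solutions of \eqref{P} are the critical points of the $C^1$ functional
$$
J(u)=\frac12\norm u^2-\int_\Omega G(u)+\int_\Omega(s\phi_1+h)u,
\qquad u\in H^1_0(\Omega).
$$
Like all the integral functionals below, it satisfies
\begin{equation}\label{lat}
J(u\vee v)+J(u\wedge v)=J(u)+J(v).
\end{equation}
For a cut-off function $\chi$ we have
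\begin{equation}\label{cut}
\norm{\chi w}^2=\int\chi^2|\nabla w|^2-\int w^2\chi\Delta\chi .
\end{equation}
We also use Hardy's inequality and, for $0\le y\in H^1(\R^2)$, Moser's
inequality \cite{Mo}
\begin{equation}\label{moser}
\int_{\{y>0\}}e^{4\pi y^2/\norm y^2}\le C\,|\{y>0\}| .
\end{equation}

Fix $t_0\ge1$ with $g>0$ on $[t_0,\infty)$, and put
$$
k(t)=g(t)\min\{1,(t-t_0)^+\},\qquad K(t)=\int_0^tk .
$$
Then $K$ is nonnegative and nondecreasing, and $K(t)/t^2\to\infty$ as
$t\to+\infty$. Since $\theta>0$, we have $tk\ge\vartheta K$ on $\R$ for
some $\vartheta\in(0,1]$. Hence
\begin{equation}\label{hom}
K(\tau t)\ge\tau^\vartheta K(t)\qquad(\tau\ge1,\ t\in\R).
\end{equation}
Moreover, for every $\ve>0$,
\begin{equation}\label{rem}
|g(t)-k(t)-\nu(t\wedge0)|\le\ve t^-+C_\ve .
\end{equation}

Let $\zeta\in H^1_0(\Omega)$ solve $-\Delta\zeta-\nu\zeta=c_*$, where the
constant $c_*>0$ is so small that $0<\zeta\le\phi_1$. Define
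$$
\sigma=\frac s{\la_1-\nu},\quad a=\sigma\max_{\partial\Omega}|\nabla\phi_1|,
\quad\ul=-\sigma(\phi_1+\delta\zeta),\quad\uu=-\sigma(\phi_1-\delta\zeta).
$$
For some constant $\ve_0\in(0,\frac12)$,
$$
-(1+\delta)\sigma\phi_1\le\ul\le\uu\le-(1-\delta)\sigma\phi_1\le-\ve_0ad .
$$
To each $u\in H^1_0(\Omega)$ we associate
$$
w=(u-\uu)^+,\qquad\cM=\tfrac14c_*\delta\sigma\int_\Omega w .
$$

\begin{lema}\label{Lbar}
The minimum $J_0=\min_{u\le0}J(u)$ is attained at some $u_0$ with
$\ul\le u_0\le\uu$. For every $u\in H^1_0(\Omega)$,
\begin{equation}\label{low}
J(u)-J_0\ge\frac12\norm w^2-\int_\Omega K(u)
-\nu^+\int_\Omega\min\Big\{\frac{w^2}2,|\uu|w\Big\}+2\cM .
\end{equation}
\end{lema}

\begin{proof}
The minimum exists because $\nu<\la_1$. We have
$-\Delta\uu+s\phi_1=\nu\uu+c_*\delta\sigma$, and \eqref{rem} gives
$$
G(\uu+w)-G(\uu)=K(u)+\nu\uu w+\nu\int_0^w(t\wedge|\uu|)\,dt+o(\sigma)w .
$$
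So $J(u\vee\uu)-J(\uu)$ is at least the right-hand side of \eqref{low}.
By \eqref{lat} it equals $J(u)-J(u\wedge\uu)$, and \eqref{low} follows.
When $u\le0$ that right-hand side is nonnegative, so that
$J(u\wedge\uu)\le J(u)$. In the same way, for $y\ge0$ and small $\ve$,
$$
J(\ul-y)-J(\ul)\ge\frac12\norm y^2-\frac{\nu+\ve}2\int y^2
+\int(c_*\delta\sigma-h-\ve|\ul|-C_\ve)y\ge0 .
$$
By \eqref{lat}, $J(u\vee\ul)\le J(u)$. Thus a minimizer can be truncated
between $\ul$ and $\uu$.
\end{proof}

We now describe the linking. Let $Y$ be a compact smooth manifold of
dimension $l\ge1$, possibly with boundary. Let $D_1,\dots,D_n$ be disjoint
closed balls, with centers $y_i$, in a chart of its interior. Put
$P=Y\times[0,1]$ and $\mathcal B=\prod_i(D_i\times[0,1])$, and denote
points of $P^n$ by $\xi=(p_i,t_i)_{i\le n}$.

\begin{prop}\label{Plink}
Let $\Gamma:P^n\to H^1_0(\Omega)$ be continuous and invariant under
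permutations of the $n$ factors. Let
$\Phi=(A_i,\beta_i)_{i\le n}:H^1_0(\Omega)\to(\R\times\R^l)^n$ be
continuous, $\cO\subset H^1_0(\Omega)$ open, and $c_-<c_+$. Assume:
\begin{itemize}
\item[(L1)] $J\circ\Gamma\le c_+$ on $P^n$, and $J\circ\Gamma\le c_-$ on
the boundary of $P^n$.
\item[(L2)] If $u\in\overline\cO$, $\Phi(u)=0$ and $J(u)\le c_+$, then
$u\in\cO$ and $J(u)>c_-$.
\item[(L3)] $\Gamma(\mathcal B)\subset\cO$, and each zero of
$\Phi\circ\Gamma$ is a permutation of a point of $\mathcal B$. At
$\Gamma(\xi)$, $\xi\in\mathcal B$, we have $A_i<0$ if $t_i=0$ and $A_i>0$
if $t_i=1$. If $p_i\in\partial D_i$, then $\beta_i\cdot(p_i-y_i)\ge0$,
with $A_i<0$ in case of equality.
\end{itemize}
If $J$ satisfies the Palais-Smale condition, it has a critical value in
$[c_-,c_+]$.
\end{prop}

\begin{proof}
Otherwise there is a deformation $\eta_\tau$, $\tau\in[0,1]$, which starts
at the identity, does not increase $J$, and finally maps $\{J\le c_+\}$
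into $\{J\le c_-\}$. Let $\mathcal F(\xi,\tau)=\Phi(\eta_\tau\Gamma(\xi))$,
and let $Z$ be the set of its zeros with
$\eta_\tau\Gamma(\xi)\in\overline\cO$. By (L1) and (L2), $Z$ is a compact
subset of the relatively open set
$$
\{(\xi,\tau)\in\operatorname{int}P^n\times[0,1):\
\eta_\tau\Gamma(\xi)\in\cO\}.
$$
Let $W$ be a permutation invariant neighborhood of $Z$, relatively compact
in this set. By (L3), $Z$ contains all zeros with $\tau=0$. Also, the
linear homotopy from $\mathcal F(\cdot,0)$ to
$\xi\mapsto(t_i-\frac12,p_i-y_i)_i$ has no zero on $\partial\mathcal B$.
So $\mathcal F(\cdot,0)$ has odd degree on $\mathcal B$.

Approximate $\mathcal F$ uniformly by a smooth invariant map
$\tilde{\mathcal F}$. The sets $\{(p_i,t_i)=(p_j,t_j)\}\times[0,1]$,
$i\ne j$, have dimension $(n-1)(l+1)+1<n(l+1)$. By Sard's theorem there is
a small regular value $z$ of $\tilde{\mathcal F}$ and
$\tilde{\mathcal F}(\cdot,0)$ outside their images. Then
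$\tilde{\mathcal F}^{-1}(z)\cap W$ is a compact one-dimensional manifold
on which permutations act freely. The boundary points of the quotient
correspond to the solutions of $\tilde{\mathcal F}(\cdot,0)=z$ in
$\mathcal B$. Their number is odd, which is impossible.
\end{proof}

\section{The problem in the half-space}\label{S3}

Let $\Hs=\{x_N>0\}$ and write $x=(x',x_N)=(x_1,x'')$. Let $\cX$ be the set
of nonnegative functions in $H^1_0(\Hs)$ with bounded support. Convergence
in $\cX$ means convergence in $H^1$ with uniformly bounded supports. For
$\kappa>0$, $v\in\cX$ and functions $z$ of $x''$, set
\begin{align*}
Q_\kappa(z)&=\int\Big(\frac\kappa2|\nabla_{x''}z|^2-K(z-\kappa ax_N)\Big)dx'',\\
I_\kappa(v)&=\frac\kappa2\norm v^2-\int_\Hs K(v-\kappa ax_N)
=\frac\kappa2\int_\Hs|\partial_1v|^2+\int_\R Q_\kappa(v(\tau,\cdot))\,d\tau .
\end{align*}
Define $I_\kappa^+$ by replacing $Q_\kappa$ with its positive part in the
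last formula. It is continuous on $\cX$, nondecreasing in $\kappa$, and at
most $\frac\kappa2\norm v^2$. Let
$$
\cU_\kappa=\Big\{v\in\cX:\ \int_\R Q_\kappa(z(\tau,\cdot))\,d\tau<0
\hbox{ for some }z\in\cX,\ z\le v\Big\},
$$
$$
E_\kappa=\inf_{\cU_\kappa}I^+_\kappa,\qquad E=E_1 .
$$
The set $\cU_\kappa$ contains $\{I_\kappa<0\}$. It is open, because
$z\wedge v_j\to z$ when $v_j\to v\ge z$. Testing with $z=\chi(x_1)v$ shows
that for $v\in\cX\setminus\cU_\kappa$,
\begin{equation}\label{safe}
Q_\kappa(v(\tau,\cdot))\ge0\ \hbox{ a.e.},\qquad I_\kappa(v)=I^+_\kappa(v),
\qquad\int K(v-\kappa ax_N)\le\frac\kappa2\norm v^2 .
\end{equation}
We call a function \emph{symmetric} if it depends only on $(|x'|,x_N)$ and
is nonincreasing in $|x'|$.

\begin{lema}\label{Lpath}
Let $v\in\cU_\kappa$ and $\ve,R>0$. There is a continuous nondecreasing
path $\gamma:[0,1]\to\cX$ of symmetric functions such that $\gamma(0)=0$,
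$I_\kappa(\gamma(1))\le-R$ and $I_\kappa(\gamma(t))\le I_\kappa^+(v)+\ve$
for all $t$.
\end{lema}

\begin{proof}
We drop the index $\kappa$. By density we may assume that
$v\in C_c^\infty(\Hs)$. After a translation in $x_1$, some function
between $0$ and $v(0,\cdot)$ has $Q<0$. After a reflection, the region
$\{x_1<0\}$ contributes at most half of $I^+(v)$. Let $z$ minimize $Q$
among the $H^1_0$ functions between $0$ and $\max_{\tau\le0}v(\tau,\cdot)$.
Then $Q(z)<0$, and \eqref{lat} gives
$Q(v(\tau,\cdot)\wedge z)\le Q(v(\tau,\cdot))$ for $\tau\le0$. Therefore
the functions
$$
v_t(x)=v(t-|x_1|,x'')\wedge z(x''),\qquad t\le0,
$$
satisfy $I(v_t)\le I^+(v)$. They vanish for $t$ very negative.

Let $\gamma_t$ be the Steiner symmetrization of $v_t$ in $x_1$. It is
nondecreasing in $t$, since the distribution functions of $v_t(\cdot,x'')$
are. Also $\gamma_0(0,\cdot)=z$. For $t>0$ put
$\gamma_t(x)=\gamma_0((|x_1|-t)^+,x'')$. Then
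$I(\gamma_t)=I(\gamma_0)+2tQ(z)\to-\infty$. Finally, symmetrize every
$\gamma_t$ in the variable $x'$.

These symmetrizations preserve order and the integral of $K$. They are
contractions in $L^2$ and do not increase the Dirichlet integral
\cite{BS}. On a compact interval of $t$ we thus obtain a nondecreasing
path, continuous in $L^2$, along which $I\le I^+(v)$. Its elements are
uniformly bounded, with uniformly bounded supports, so the integral of $K$
is Lipschitz in $L^2$ on their convex hull. The Dirichlet integral is
convex. Hence a fine piecewise linear interpolation gives $\gamma$.
\end{proof}

Let $H$ be defined by $K(H)=a^2$. Then $H\to\infty$ and $H=o(a)$.

\begin{lema}\label{LE}
There are constants $L,C,c_0>0$ such that:
\begin{itemize}
\item[(a)] $E_{\tau\kappa}\le\tau^LE_\kappa$ for $\tau\ge1$ and $\kappa>0$.
\item[(b)] $0<E\le CH^Na^{2-N}$. In particular $E=o(a^2)$.
\item[(c)] If $0\le y\in H^1_0(\Omega)$ and $\norm y^2\le c_0E$, then
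$$
\int_\Omega K(y-\ve_0ad)\le C\big(\norm y^2/E\big)^{1/L}\norm y^2 .
$$
\end{itemize}
\end{lema}

\begin{proof}
(a) Let $\alpha=\tau^{3/\vartheta}$, $\la=\alpha/\tau$ and
$\tilde v(x)=\alpha v(x/\la)$. By \eqref{hom},
$$
Q_{\tau\kappa}(\tilde v(\la x_1,\cdot))\le\tau^3\la^{N-1}Q_\kappa(v(x_1,\cdot)).
$$
So $v\mapsto\tilde v$ maps $\cU_\kappa$ into $\cU_{\tau\kappa}$, and
$I^+_{\tau\kappa}(\tilde v)\le\tau^3\la^NI^+_\kappa(v)$.

(b) Fix $\psi\in\cX$ with $\psi\ge x_N+1$ on some ball, and let
$v=\tau H\psi(ax/\tau H)$. By \eqref{hom},
$I_1(v)\le(\tau H/a)^Na^2(C-c\tau^\vartheta)$, which is negative for a
large constant $\tau$. Hence $E\le\frac12\norm v^2\le CH^Na^{2-N}$.

By Lemma \ref{Lpath}, $E>0$ will follow if
$\int K(v-ax_N)\le\frac14\norm v^2$ for all small $v\in\cX$. If $N\ge3$
this follows from $K(t)\le C|t|^{2^*}$. If $N=2$, the function
$y=(v-ax_N)^+$ satisfies $\norm y\le\norm v$ and, by Hardy's inequality,
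$|\{y>0\}|\le4\norm v^2/a^2$. Now use \eqref{moser} and
$K(t)\le Ce^{t^2}$.

(c) Take finitely many cut-off functions $\chi_j$ such that the sets
$\{\chi_j=1\}$ cover $\overline\Omega$ and each support lies in a chart
mapping into $\overline\Hs$ with $x_N\le Cd$. The image $v_j\in\cX$ of
$\chi_jy$ satisfies $\norm{v_j}^2\le C_1\norm y^2$. Let
$\kappa=(C_1\norm y^2/E)^{1/L}$. If $c_0$ is small, then $\kappa\le1$ and
$\kappa x_N\le\ve_0d$. By (a), $I_\kappa^+(v_j)<\kappa^LE\le E_\kappa$.
Thus $v_j\notin\cU_\kappa$, and we sum the last inequality in
\eqref{safe} over $j$.
\end{proof}

The following quantity compares $E$ with the cost of an interior peak:
$$
\Theta=E^{\frac2{N-2}}\sup_{t\ge a}\frac{K(t)}{t^{2^*}}\quad(N\ge3),
\qquad
\Theta=E\,\sup_{t\ge a}\frac{\log(K(t)/t^2)}{t^2}\quad(N=2).
$$

\section{Peaks on the boundary}\label{S4}

In this section $s\to+\infty$ along a sequence for which $\Theta\to0$.

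\begin{prop}\label{Pbd}
Let $n\ge1$ and $\ve\in(0,\frac12)$. For large $s$, if $J$ satisfies the
Palais-Smale condition, it has a critical value within $\ve E$ of
$J_0+nE$.
\end{prop}

We first show that the interior of $\Omega$ plays no role at this level.

\begin{lema}\label{Lint}
Fix $M,\tau>0$. Then $\int K(y-\tau a)=o(E)$, uniformly for
$0\le y\in H^1(\R^N)$ with $\norm y^2\le ME$ and $|\{y>0\}|\le M$.
\end{lema}

\begin{proof}
We may assume $\tau\le1$. Replacing $y$ by $y/\tau$ and enlarging $M$, it
suffices to estimate $\int_{\{y>a\}}K(y)$. If $N\ge3$, this is
$O(\Theta E)$ by Sobolev's inequality. If $N=2$ and $t\ge a$, put
$\xi=t^2/E\ge a^2/E\to\infty$. Then
$K(t)\le E\xi e^{\Theta\xi}=o(E)e^{4\pi\xi/M}$, and \eqref{moser} applies.
\end{proof}

Let $\hat a=(1+3\delta)a$ and
$\hat I(v)=\frac12\norm v^2-\int_\Hs K(v-\hat ax_N)$. The last property in
the next lemma will allow peaks to overlap.

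\begin{lema}\label{Ltest}
There is $M=M(\delta)$ such that, for every $r>0$ and all large $s$, there
is a continuous path $\gamma:[0,1]\to\cX$ of symmetric functions supported
in $\{|x|\le r\}$, with $\gamma(0)=0$, $\hat I(\gamma(1))=-\delta E$ and
\begin{gather*}
\hat I(\gamma(t))\le(1+C\delta)E,\qquad
\norm{\gamma(t)}^2+\int K(\gamma(t)-\hat ax_N)\le ME,\\
\hat I(y)\ge-\delta E\quad\hbox{for all }y\in\cX\hbox{ with }y\le\gamma(t).
\end{gather*}
\end{lema}

\begin{proof}
Lemmas \ref{Lpath} and \ref{LE}(a) give a nondecreasing symmetric path
$\gamma$ along which
$\hat I+\frac{3\delta}2\norm\cdot^2=I_{1+3\delta}\le(1+C\delta)E$. Stop it
when $\hat I$ first equals $-E$. Then $\norm\gamma^2$ and
$\int K(\gamma-\hat ax_N)$ are at most $CE/\delta$.

We claim that for each fixed $r'>0$,
\begin{equation}\label{tail}
\int_{\{|x|\ge2r'\}}K(\gamma-\hat ax_N)=o(E)\quad\hbox{uniformly in }t.
\end{equation}
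The function $y=(\gamma-ax_N/2)^+$ has $\norm y\le\norm\gamma$ and, by
Hardy's inequality, $|\{y>0\}|=O(E/a^2)$. On $\{x_N\ge r'\}$ we have
$\gamma-\hat ax_N\le y-ar'/2$, and Lemma \ref{Lint} applies. Next, there
is $x'$ with $|x'|<r'$ and $\int|\partial_N\gamma|^2dx_N=O(E)$. On this
vertical line
$$
\gamma-ax_N\le\frac1{4a}\int|\partial_N\gamma|^2dx_N=O(E/a)=o(H),
$$
by Lemma \ref{LE}(b). By symmetry the same bound holds on
$\{|x'|\ge r'\}$. There $K(\gamma-\hat ax_N)=o(a^2)$ by \eqref{hom}, and
it vanishes outside $\{y>0\}$. This proves \eqref{tail}.

Multiply $\gamma$ by a radial nonincreasing cut-off $\chi$, supported in
$\{|x|\le r\}$ and equal to $1$ near $0$, with
$|\nabla\chi|\le\delta^2/|x|$. By Hardy's inequality and \eqref{tail},
this raises $\hat I$ by at most $C\delta E$. The new path, still called
$\gamma$, ends below $-E/2$ if $\delta$ is small.

The function $t\mapsto\min\{\hat I(y):0\le y\le\gamma(t)\}$ is lower
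semicontinuous by weak compactness. It is upper semicontinuous because
$y\wedge\gamma(t')\to y$ as $t'\to t$. So it equals $-\delta E$ at some
$t^*$. Let $z\le\gamma(t^*)$ be a minimizer; symmetrizing, we may take it
symmetric. For $t\le t^*$ we have $\gamma(t)\vee z\le\gamma(t^*)$, so
\eqref{lat} gives $\hat I(\gamma(t)\wedge z)\le\hat I(\gamma(t))$. The path
$\gamma(t)\wedge z$, $0\le t\le t^*$, has all the stated properties.
\end{proof}

For $p\in\partial\Omega$ let $\Psi_p(x',x_N)$ be the point at distance
$x_N$ along the inner normal at $\exp_p(x')\in\partial\Omega$. In these
coordinates $d=x_N$, and the metric is Euclidean up to a factor
$1+O(|x|)$.

Let $p_0$ maximize $|\nabla\phi_1|$ on $\partial\Omega$, and put
$\kappa=1-3\delta$. Choose a half-ball in the chart $\Psi_{p_0}$ so small
that $\uu\le-\kappa ad$ there, and that flat and true volumes and
Dirichlet integrals have ratios in $[1-\delta,1+\delta]$. We identify it
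with its image and call it \emph{the chart}. Choose
$y_1,\dots,y_n\in\partial\Hs$ and $\rho>0$ so that the half-balls
$B(y_i,4\rho)$ are disjoint and lie in the chart. Finally choose
$r<\rho/10$ so small that $rM$ is small compared with $\delta$ and
$\ul\ge-(1+2\delta)ad$ on $\{d\le r\}$.

With $\gamma$ from Lemma \ref{Ltest}, let
$U_{p,t}=\gamma(t)\circ\Psi_p^{-1}-\hat ad$ on $\Psi_p(\{|x|\le r\})$, and
$U_{p,t}=-\infty$ elsewhere. By symmetry this does not depend on a choice
of tangent frame at $p$. We take $Y=\partial\Omega$,
$D_i=\{p\in Y:|p-y_i|\le\rho/2\}$ and
\begin{equation}\label{Gam}
\Gamma(\xi)=u_0\vee U_{p_1,t_1}\vee\dots\vee U_{p_n,t_n}.
\end{equation}

\begin{lema}\label{Linc}
If $u\ge\ul$, then $J(u\vee U_{p,t})\le J(u)+\hat I(\gamma(t))+3\delta E$.
\end{lema}

\begin{proof}
Write $U=U_{p,t}$, $\gamma=\gamma(t)\circ\Psi_p^{-1}$ and
$S=\{\gamma>\delta ad\}$. Then $\{U>u\}\subset S$. By Hardy's inequality
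$|S|=O(E/a^2)=o(1)$, so that
\begin{equation}\label{small}
a\int_S\gamma\le a|S|^{1/2}\norm\gamma_{L^2(S)}=o(E).
\end{equation}
Let $y=\gamma-(U-u)^+$. Then $0\le y\le\gamma$, and $u=y-\hat ad$ on
$\{U>u\}$. The quantities $s\phi_1+h$, $\hat a\Delta d$, and $g-k$ on
$[\min\ul,\infty)$ are all $O(a)$. Integrating by parts and using
\eqref{small}, we find
$$
J(u\vee U)-J(u)=\frac12\int\big(|\nabla\gamma|^2-|\nabla y|^2\big)
-\int\big(K(\gamma-\hat ad)-K(y-\hat ad)\big)+o(E).
$$
In the coordinates $\Psi_p$ this is at most
$\hat I(\gamma)-(1-Cr)\hat I(y)+CrME+o(E)$. Now use
$\hat I(y)\ge-\delta E$.
\end{proof}

Adding the peaks one at a time, we obtain (L1) for small $\delta$, with
$$
c_+=J_0+(1+C\delta)nE,\qquad c_-=J_0+(n-\ve)E .
$$

We next define $\Phi$ and $\cO$. Let $\mathcal V_i$ be the set of $u$ for
which there are $q\in\partial\Hs$ with $|q-y_i|\le\rho$, and
$z\in\cU_\kappa$ supported in $\overline B(q,\rho/4)$, such that $z\le w$.
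It is open. With distances taken in $H^1_0(\Omega)$, put
\begin{gather}
A_i(u)=\dist(u,\mathcal V_i^c)-\dist(u,\mathcal V_i),\qquad
\beta_i(u)=\int_{B(y_i,2\rho)}(x'-y_i)|\nabla w|^2,\notag\\
\cR(\tau)=\int_{\Omega\setminus\bigcup_iB(y_i,\tau)}|\nabla w|^2,\label{R}\\
\cO=\{u:\ \norm w^2<M'E,\ \cR(\rho)<c_1E\}.\notag
\end{gather}
The integral $\beta_i$ is the flat one, $M'=2nM+4(n+2)/\delta$, and $c_1$
is a small constant independent of $\delta$. By continuity of
$I^+_\kappa$, if $A_i(u)\ge0$ there is $q_i\in\partial\Hs$, with
$|q_i-y_i|\le\rho$, such that
\begin{equation}\label{ridge}
I_\kappa^+(\chi w)\ge E_\kappa\ge\kappa^LE
\end{equation}
for every cut-off $\chi$ in the chart equal to $1$ near
$\overline B(q_i,\rho/4)$. In particular $A_i<0$ if $\nabla w=0$ in
$B(y_i,2\rho)$.

Let us check (L3). For $u=\Gamma(\xi)$ we have
$w=\max_i(U_{p_i,t_i}-\uu)^+$, and each of these peaks is supported very
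near its $p_i$. If $\Phi(u)=0$, every $B(y_i,2\rho)$ meets a peak, and
hence exactly one. The condition $\beta_i=0$ puts its center in $D_i$. The
sign conditions for $t_i=0$ and for $p_i\in\partial D_i$ are then clear.

For $\xi\in\mathcal B$, each peak has the form $w_i=(\gamma-\psi)^+$ with
$\psi=\hat ad+\uu$ and $\Delta\psi=O(a)$. Thus
$\norm{w_i}^2=\int\nabla\gamma\cdot\nabla w_i+\int w_i\Delta\psi$, and
\eqref{small} gives
\begin{equation}\label{peak}
\norm{w_i}^2\le\norm\gamma^2+o(E).
\end{equation}
Since $\cR(\rho)=0$, we get $\Gamma(\xi)\in\cO$. If $t_i=1$, we use
$w_i-\kappa ad\ge U_{p_i,1}$ and $\kappa(1+\delta)\le1-\delta$ to find, in
the chart,
$$
I_\kappa(w_i)\le(1-\delta)\big(\hat I(\gamma(1))+CrME\big)+o(E)<0 .
$$
So $\Gamma(\xi)\in\mathcal V_i$ and $A_i>0$.

Proposition \ref{Pbd} now follows from Proposition \ref{Plink} and the
next lemma.

\begin{lema}\label{LL2}
Condition {\rm(L2)} holds if first $c_1$ and then $\delta$ are chosen
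small, and $s$ is large.
\end{lema}

\begin{proof}
Consider any sequence of functions $u\in\overline\cO$ with $\Phi(u)=0$ and
$J(u)\le c_+$, as $s\to+\infty$. It suffices to prove the conclusion along
a subsequence. Define measures $\mu_s$ and $\omega_s$ on $\overline\Omega$
as follows. In the chart they have flat densities $|\nabla w|^2/E$ and
$K(w-\kappa ax_N)/E$. Elsewhere they have true densities $|\nabla w|^2/E$
and $K(u)/E$. Since $u\in\partial\mathcal V_i$, we have
$u\notin\mathcal V_i$. Hence
\begin{equation}\label{loc}
\chi w\notin\cU_\kappa\quad\hbox{if $\chi$ is supported in $B(x,\rho/4)$,
with $x\in\partial\Hs\cap\overline B(y_i,\rho)$.}
\end{equation}

\emph{Step 1: passage to the limit.} Near interior points
$\omega_s\to0$, by Lemma \ref{Lint}. Near boundary points in
$\overline B(y_i,\rho)$, $\omega_s$ is bounded by \eqref{loc} and
\eqref{safe}. Near any other boundary point, Poincar\'e's inequality on a
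small half-ball gives a cut-off with $\norm{\chi w}^2\le Cc_1E$, and Lemma
\ref{LE}(c) applies. So $\omega_s$ is bounded. Then \eqref{low} gives
$\int w=O(E/a)=o(\sqrt E)$. As $w/\sqrt E$ is bounded in $H^1_0$, we
conclude that $\int w^2=o(E)$. The last term in \eqref{cut} is therefore
negligible for every fixed $\chi$.

Along a subsequence, $\mu_s\rightharpoonup\mu$,
$\omega_s\rightharpoonup\omega$, and the points $q_i$ of \eqref{ridge}
converge. We keep the name $q_i$ for their limits. The measure $\omega$ is
carried by $\partial\Omega$. Applying Lemma \ref{LE}(c) with cut-offs
shrinking to a compact set $S$, we get
\begin{equation}\label{atom}
\omega(S)\le C\mu(S)^{1+1/L}\quad\hbox{whenever }\mu(S)\le c_0/4 .
\end{equation}
In particular $\omega$ is purely atomic.

\emph{Step 2: the measure $\varpi=\frac\kappa2\mu-\omega$ satisfies}
\begin{equation}\label{coer}
\varpi(S)\ge c\min\{\mu(S),1\}\quad\hbox{for all Borel sets }S.
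\end{equation}
It is enough to consider $S=\{x\}$ with $x\in\partial\Omega$. If $x$ lies
in no $\overline B(y_i,\rho)$, then $\mu(\{x\})\le2c_1$ and we use
\eqref{atom}. Otherwise take $\chi$ as in \eqref{loc}, equal to $1$ near
$x$. If $\chi w\in\cU_{1/2}$, then
$$
I_\kappa(\chi w)=I_\kappa^+(\chi w)\ge I^+_{1/2}(\chi w)\ge2^{-L}E .
$$
If not, \eqref{safe} gives $I_\kappa(\chi w)\ge\frac18\norm{\chi w}^2$.
Letting $s\to\infty$ and then shrinking $\chi$ to $x$ proves \eqref{coer}.

\emph{Step 3: $\varpi(S_i)\ge\kappa^L$, where
$S_i=\overline B(q_i,\rho/4)$.} Let $Z\subset S_i$ be a finite set of
atoms of $\omega$ and let $\tau>0$ be small. For $x\in Z$ take a cut-off
$\chi_x$ equal to $1$ on $B(x,\tau)$ and supported in $B(x,2\tau)$. Take
$\chi$ equal to $1$ on $B(q_i,\rho/4+3\tau)$ and supported in
$B(q_i,\rho/4+4\tau)$. For large $s$ we have $\chi_xw\notin\cU_\kappa$.
This is \eqref{loc} if $x\in\overline B(y_i,\rho)$, and otherwise it
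follows from $\norm{\chi_xw}^2\le3c_1E<E_\kappa$.

So $Q_\kappa\ge0$ on almost every slice of each $\chi_xw$. Compare a slice
of $\chi w$ with the sum of these slices; the functions agree on the balls
$B(x,\tau)$. We obtain
$$
\int_\R Q_\kappa(\chi w)^-dx_1\le
\frac12\sum_{x\in Z}\int_{B(x,\tau)^c}|\nabla(\chi_xw)|^2
+\int_{\Hs\setminus\bigcup_xB(x,\tau)}K(\chi w-\kappa ax_N).
$$
The left-hand side is $I^+_\kappa(\chi w)-I_\kappa(\chi w)$. Hence
\eqref{ridge} yields
$$
\kappa^LE\le\frac\kappa2\norm{\chi w}^2
-\sum_{x\in Z}\int_{B(x,\tau)}K(w-\kappa ax_N)
+\frac12\sum_{x\in Z}\int_{B(x,\tau)^c}|\nabla(\chi_xw)|^2 .
$$
Letting $s\to\infty$ and then $\tau\to0$, we get
$\kappa^L\le\frac\kappa2\mu(S_i)-\omega(Z)$. Now let $Z$ exhaust the atoms
in $S_i$.

\emph{Step 4: conclusion.} Let $S_0=\overline\Omega\setminus\bigcup_iS_i$.
From \eqref{low}, the inequality $\omega\le\frac12\mu$ and Steps 2 and 3,
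\begin{align*}
(1+C\delta)n\ge\liminf\frac{J(u)-J_0}E
&\ge\frac{1-\delta}2\mu(\overline\Omega)-(1+\delta)\omega(\overline\Omega)\\
&\ge n\kappa^L+c\min\{\mu(S_0),1\}+\frac\delta2\mu(\overline\Omega).
\end{align*}
For small $\delta$ this gives $J(u)>c_-$, $\norm w^2<M'E$ and
$\mu(S_0)\le Cn\delta$. Since $\mu(S_i)\ge1$ and $\beta_i(u)=0$, we have
$|q_i-y_i|\le\rho/3+2\rho\mu(S_0)<\rho/2$. Thus $S_i\subset B(y_i,\rho)$,
and $\limsup\cR(\rho)/E\le2\mu(S_0)<c_1$. So $u\in\cO$.
\end{proof}

\section{Peaks in the interior}\label{S5}

Now $s\to+\infty$ along a sequence on which $\Theta$ is bounded below by a
positive number. Constants may depend on that number. Put
$b_0=\sigma\max\phi_1$ and $b=(1-2\delta)b_0$.

If $N\ge3$, fix $\ve_1=\ve_1(\delta)\in(0,1)$ with
$\nu^+\ve_1b\le\frac14c_*\delta\sigma$, and let
$$
F(t)=K(t-b)+F_0(t),\qquad
F_0(t)=8\nu^+\int_0^t\min\{(\tau-\ve_1b)^+,b\}\,d\tau .
$$
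Considering separately $w\le2\ve_1b$ and $w>2\ve_1b$, we deduce from
\eqref{low} that
\begin{equation}\label{low2}
J(u)-J_0\ge\frac12\norm w^2-\int_\Omega\big(K(u)+F_0(w)\big)+\cM .
\end{equation}
The function $F'$ is continuous and subcritical, and vanishes near $0$. By
Berestycki and Lions \cite[Section 5]{BL}, the minimum of $\norm z^2$ in
$\mathcal D^{1,2}(\R^N)$ under the constraint $\int F(z)=1$ is attained.
A dilate of a minimizer is a positive, radial, nonincreasing solution $v$
of $-\Delta v=F'(v)$. With $T=\norm v^2$ we have $\int F(v)=T/2^*$ and
\begin{equation}\label{sob}
\int F(z)\le\frac T{2^*}\Big(\frac{\norm z^2}T\Big)^{\frac N{N-2}}
\qquad(0\le z\in\mathcal D^{1,2}(\R^N)).
\end{equation}

If $N=2$, we use the corresponding theorem of Berestycki, Gallou\"et and
Kavian \cite{BGK}; see also \cite{JT1}. It gives a positive, radial,
nonincreasing solution $v\in H^1(\R^2)$ of $-\Delta v+v=k(v-b)$ with
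$\int K(v-b)=\frac12\int v^2$, such that $T=\norm v^2$ satisfies
\begin{equation}\label{sob2}
\norm z^2\ge T\quad\hbox{if }\ 0\le z\in H^1(\R^2),\ z\ne0,\
\int K(z-b)\ge\frac12\int z^2 .
\end{equation}

\begin{prop}\label{Pint}
Let $n\ge1$ and $\ve>0$. For every small $\delta$ and all large $s$, if
$J$ satisfies the Palais-Smale condition, it has a critical value within
$\ve T/N$ of $J_0+nT/N$.
\end{prop}

The energy of a peak varies with its position by an amount $\cE$ which may
be far smaller than $T$. All errors must be compared with it. Write
$v_\la=v(\cdot/\la)$, and let $\bar\la^2=\frac N{N-2}$ if $N\ge3$ and
$\bar\la^2=T/\int v^2$ if $N=2$.

\begin{lema}\label{Lgs}
We have $T\le CE$ and $\bar\la>1$. There is $\cE\in(0,2T]$ such that, for
every fixed $\tau\in(0,1]$,
\begin{itemize}
\item[(a)] $\norm{v\wedge\tau b}^2=(\tau+o(1))\cE$;
\item[(b)] $S_\tau=\{v_{\bar\la}>\tau b\}$ is a ball of radius $o(1)$, and
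$a\int_{S_\tau}v_{\bar\la}=o(\cE)$.
\end{itemize}
\end{lema}

\begin{proof}
Let $N\ge3$. Testing \eqref{sob} with $z=(t+b)\min\{1,|x|^{2-N}\}$,
$t\ge a$, gives $T^{2/(N-2)}\le Ct^{2^*}/K(t)$. Hence $T\le CE=o(b^2)$.
Put $\fm=\int F'(v)$ and $\cE=b\fm$. Since $\ve_1b\fm\le\int F'(v)v=T$, we
have $\fm=o(b)$. Newton's theorem gives $v\le C\fm|x|^{2-N}$, which
implies (b). Also $\norm{v\wedge\tau b}^2=\int F'(v)(v\wedge\tau b)$, and
$\int_{\{v<b\}}F'(v)\le Cb|S_{\ve_1}|=o(\fm)$. This proves (a), and
$\cE\le2T$ follows.

Let $N=2$. For $t\ge a$ we test \eqref{sob2} with
$$
z=(t+b)\min\Big\{1,\frac{\log^+(1/|x|)}{\log(1/r)}\Big\},\qquad
r^2=\frac{C_1t^2}{K(t)},
$$
where $C_1$ is a large constant. We get $T\le Ct^2/\log(K(t)/t^2)$, so
again $T\le CE=o(b^2)$. Outside the disc $\{v>b\}$, of radius $r_0$, we
have $v=\frac\fm{2\pi}\mathsf K_0(|x|)$ for some $\fm>0$, where
$\mathsf K_0$ is the modified Bessel function. Put $\cE=b\fm$. The bound
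$\norm{v\wedge b}^2=o(b^2)$ forces $r_0\to0$, and hence $\fm=o(b)$. As
$r\to0$ we have $\mathsf K_0(r)=\log(1/r)+O(1)$ and
$r\mathsf K_0'(r)\to-1$. This gives (a), and shows that $\{v>\tau b\}$ has
radius at most $Ce^{-2\pi\tau b/\fm}$. Consequently
$c\fm^2\le\int v^2=o(\cE)$, and $1<\bar\la\le Cb/\fm$. Thus
$b^2|S_\tau|=o(\cE)$. Finally
$\int_{S_\tau}v_{\bar\la}\le(b+C\sqrt T)|S_\tau|$, which gives (b).
\end{proof}

Let $b'=4\delta b_0$, $V=v+v\wedge b'$ and
$\tilde I(y)=\frac12\norm y^2-\int_{\R^N}K(y-b-b')$. If $N\ge3$, set
$\gamma(t)=V(\cdot/t\bar\la)$, with $\gamma(0)=0$. If $N=2$, let $\gamma$
first run along the segment from $0$ to $V$, and then through the dilates
$V(\cdot/\la)$, $1\le\la\le\bar\la$.

\begin{lema}\label{Ltest2}
For $t\in[0,1]$ and $0\le y\le\gamma(t)$,
\begin{gather}
\tilde I(\gamma(t))\le\frac TN+C\delta\cE,\qquad
\tilde I(\gamma(1))\le C\delta\cE,\qquad\tilde I(y)\ge-o(\cE),\label{t1}\\
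\tilde I(\gamma(t))-\frac12\norm{\gamma(t)\wedge\tfrac12b_0}^2
\le\frac TN-c\cE+C\delta\cE .\label{t2}
\end{gather}
\end{lema}

\begin{proof}
We have $K(V-b-b')=K(v-b)$. By Lemma \ref{Lgs},
$\norm V^2\le T+C\delta\cE$ and $\norm{V\wedge\frac12b_0}^2\ge\cE/5$. If
$N=2$, then $\bar\la^2\int K(v-b)=T/2$, and all the upper bounds follow.
If $N\ge3$, then $\int F_0(v)=o(\cE)$ by Lemma \ref{Lgs}(b), so
$$
\tilde I(V(\cdot/\la))\le
T\Big(\frac{\la^{N-2}}2-\frac{\la^N}{2^*}\Big)+C\delta\cE .
$$
The bracket has its strict maximum $1/N$ at $\la=1$ and vanishes at
$\bar\la$. This gives the upper bounds in \eqref{t1}. To get \eqref{t2},
distinguish $\la\ge\frac12$ from $\la<\frac12$ and use $\cE\le2T$.

For the lower bound let $z=(y-b')^+$. Then $z\le v_{\bar\la}$, $z$
vanishes outside $S_\delta$, and
$\tilde I(y)\ge\frac12\norm z^2-\int K(z-b)$. Since
$\int K(z-b)\le\frac12\bar\la^{N-2}T$, we may assume that
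$\norm z^2<\bar\la^{N-2}T$. If $N\ge3$, \eqref{sob} then gives
$\int K(z-b)\le\frac12\norm z^2$. If $N=2$, \eqref{sob2} gives
$\int K(z-b)\le\frac12\int z^2\le C|S_\delta|T=o(\cE)$.
\end{proof}

Let $Y=\{d\ge r_1\}$, with $r_1$ so small that $Y$ is smooth and
$\phi_1\le\frac14\max\phi_1$ on $\{d\le2r_1\}$. Put
$U_{p,t}=\gamma(t)(\cdot-p)-b-b'$ and define $\Gamma$ by \eqref{Gam}. If
$u\ge\ul$, the set $\{U_{p,t}>u\}$ lies in the small ball
$p+S_{\delta/2}$. Lemma \ref{Lgs}(b) now replaces \eqref{small} in the
proof of Lemma \ref{Linc}, and gives
$$
J(u\vee U_{p,t})-J(u)=\tilde I(\gamma(t))-\tilde I(y)+o(\cE),
$$
where $y=\gamma(t)-(U_{p,t}-u)^+(\cdot+p)$ lies between $0$ and
$\gamma(t)$. By \eqref{t1}, each peak adds at most $T/N+C\delta\cE$ to the
energy, and at most $C\delta\cE$ if $t\in\{0,1\}$.

If some $p_i\in\partial Y$, we add that peak first, so that $u=u_0$. Then
$y\le b+b'$ and $y\wedge\frac12b_0=\gamma(t)\wedge\frac12b_0$. Hence
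$\tilde I(y)\ge\frac12\norm{\gamma(t)\wedge\frac12b_0}^2$, and \eqref{t2}
applies. For small $\delta$ we have proved (L1) with
$$
c_+=J_0+\frac{nT}N+Cn\delta\cE,\qquad c_-=J_0+\frac{nT}N-2n\delta\cE .
$$

Choose disjoint balls $B(y_i,4\rho)$ in the interior of $Y$, so close to a
maximum point of $\phi_1$ that $\uu\le-b$ on them. Let
$D_i=\overline B(y_i,\rho/2)$. With $\cR$ as in \eqref{R} and a small
constant $c_1$, put
\begin{gather*}
\cO=\{u:\ \norm w^2<4nT,\ \cR(\rho)+\cM<c_1T\},\qquad
\beta_i=\int_{B(y_i,2\rho)}(x-y_i)|\nabla w|^2,\\
A_i=\begin{cases}
\int_{B(y_i,2\rho)}|\nabla w|^2-T&\hbox{if }N\ge3,\\[1mm]
\int_{B(y_i,3\rho/2)}K(u)-C_0\int_\Omega w^2-\delta\cE&\hbox{if }N=2 .
\end{cases}
\end{gather*}
Here $C_0$ is an absolute constant such that the disc of radius $3\rho/2$
is covered by $C_0$ discs of radius $\rho/10$ centered in it.

Condition (L3) is checked as in Section \ref{S4}. The zeros and the signs
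for $t_i=0$ and $p_i\in\partial D_i$ are found in the same way. On
$\mathcal B$ we have $\cR(\rho)=0$ and $\cM=o(\cE)$. As in \eqref{peak},
each peak satisfies $\norm{w_i}^2\le\norm{\gamma(t_i)}^2+o(\cE)\le3T$. So
$\Gamma(\mathcal B)\subset\cO$. If $t_i=1$, then
$$
\int_{B(y_i,\rho)}K(u)\ge\tfrac12\bar\la^{N-2}T-o(T).
$$
For $N=2$ this gives $A_i>0$, because $\int w^2=o(T)$. For $N\ge3$ it
gives $\int F(w_i)>T/2^*$, and $A_i>0$ follows from \eqref{sob}.

Proposition \ref{Pint} is thus reduced to the following lemma.

\begin{lema}\label{LL22}
Condition {\rm(L2)} holds if first $c_1$ and then $\delta$ are chosen
small, and $s$ is large.
\end{lema}

\begin{proof}
Let $u\in\overline\cO$, $\Phi(u)=0$ and $J(u)\le c_+$. Constants may
depend on $n$.

\emph{The case $N=2$.} Nash's inequality gives
$\int w^2\le C\norm w\int w=o(\cM)$, and $\cM\le c_1T$. Since $A_i=0$, one
of the covering discs $B(q_i,\rho/10)$ satisfies
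$\int_{B(q_i,\rho/10)}K(u)>\int_\Omega w^2$. We apply \eqref{sob2} to
$\chi w$, where $\chi=1$ on this disc and $\chi$ is supported in
$B(q_i,\rho/5)$. By \eqref{cut},
\begin{equation}\label{core}
\int_{B(q_i,\rho/5)}|\nabla w|^2\ge T-o(\cM).
\end{equation}
The integral of $K(u)$ over $B(y_i,3\rho/2)$ is $\delta\cE+o(\cM)$. Take a
cut-off $\chi$ equal to $1$ on $B(y_i,3\rho)\setminus B(y_i,3\rho/2)$ and
supported in $B(y_i,4\rho)\setminus B(y_i,\rho)$. Then
$\norm{\chi w}^2<T$. By \eqref{sob2}, the integral of $K(u)$ over the
first annulus is at most $\frac12\int w^2=o(\cM)$. Outside
$\bigcup_iB(y_i,3\rho)$ it is at most $\frac14\cR(2\rho)+o(\cM)$, by Lemma
\ref{LE}(c) and $T\le CE$.

Let $\cR'$ be the Dirichlet integral of $w$ outside
$\bigcup_iB(q_i,\rho/5)$. From \eqref{low} and \eqref{core},
\begin{align*}
J(u)-J_0&\ge\frac12\norm w^2-\frac14\cR(2\rho)-n\delta\cE+(2-o(1))\cM\\
&\ge\frac{nT}2-n\delta\cE+\frac14\cR'+\cM .
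\end{align*}
Hence $J(u)>c_-$, $\norm w^2<4nT$ and $\cR'+\cM\le C\delta T$. Together
with \eqref{core} and $\beta_i=0$, this gives $|q_i-y_i|\le\rho/2$. Thus
$\cR(\rho)\le\cR'$, and $u\in\cO$.

\emph{The case $N\ge3$: the energy bound.} For $j\ge0$ put
$$
\rho_j=(2-2^{-j})\rho,\qquad z_j=\frac{\cR(\rho_j)+\cM}T,\qquad
\Omega_j=\Omega\setminus\bigcup_iB(y_i,\rho_j).
$$
Then $z_0\le c_1$. Let $\alpha=\min\{\frac1L,\frac2{N+2}\}$ and
$\varrho=4^{-1/\alpha}$. We claim that if $z_j\le c_1\varrho^j$, then
\begin{equation}\label{iter}
\frac{J(u)-J_0}T\ge\frac nN+\frac13z_{j+1}-Cc_1^\alpha z_j .
\end{equation}

Let $\rho'=\frac12(\rho_j+\rho_{j+1})$. Take cut-offs $\chi_i$ equal to
$1$ on $B(y_i,\rho')$ and supported in $B(y_i,\rho_{j+1})$. Take also
$\chi_0$, supported in $\Omega_j$ up to $\partial\Omega$ and equal to $1$
outside $\bigcup_iB(y_i,\rho')$. Their Laplacians are at most
$C4^j\rho^{-2}$. Sobolev's inequality holds in $\Omega_j$ uniformly in
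$j$, for functions vanishing on $\partial\Omega$. Interpolating between
$L^1$ and $L^{2^*}$ and using $T=o(\sigma^2)$, we get
$$
\int_{\Omega_j}w^2=O(1)\Big(\frac\cM\sigma\Big)^{\frac4{N+2}}
\cR(\rho_j)^{\frac N{N+2}}=o(1)\,z_j^{1+\alpha}T,
$$
uniformly in $j$. Since $4^jz_j^\alpha\le c_1^\alpha$, the last term in
\eqref{cut} is at most $c_1^\alpha z_jT$ for each of these cut-offs.

In particular $\norm{\chi_0w}^2\le2z_jT$. We use Lemma \ref{LE}(c), the
bound $T\le CE$, and $F_0(t)=O(a^{2-2^*})t^{2^*}$, to obtain
\begin{equation}\label{out}
\int_{\Omega\setminus\bigcup_iB(y_i,\rho')}\big(K(u)+F_0(w)\big)
\le Cz_j^{1+\alpha}T .
\end{equation}
Let $x_iT$ be the Dirichlet integral of $w$ over
$B(y_i,2\rho)\setminus B(y_i,\rho_{j+1})$. As $A_i=0$, we have
$\norm{\chi_iw}^2\le(1-x_i+c_1^\alpha z_j)T$. The derivative of
$t^{N/(N-2)}/2^*$ at $t=1$ is $\frac12$. So for small $c_1$, \eqref{sob}
gives
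$$
\int_{B(y_i,\rho')}\big(K(u)+F_0(w)\big)\le\int F(\chi_iw)
\le\Big(\frac1{2^*}-\frac{x_i}3+c_1^\alpha z_j\Big)T .
$$
Inserting these bounds and $\norm w^2=nT+\cR(2\rho)$ in \eqref{low2}
proves \eqref{iter}.

Choose $c_1$ with $Cc_1^\alpha\le\varrho/3$. If $z_{j+1}\ge\varrho z_j$
for some $j$, we apply \eqref{iter} to the first such $j$. Otherwise
\eqref{iter} holds for all $j$, and $z_j\to0$. In both cases
$J(u)\ge J_0+nT/N>c_-$.

\emph{The case $N\ge3$: $u\in\cO$.} Clearly $\norm w^2<4nT$. As in Lemma
\ref{LL2} we argue along a subsequence, on which
$|\nabla w|^2/T\rightharpoonup\mu$. The bound $\cM\le c_1T$ implies
$\int w^2=o(T)$. Take $j=0$ above, so that $\rho'=5\rho/4$. Let
$\tau_i\le1$ be the largest mass of an atom of $\mu$ in
$\overline B(y_i,\rho')$, or $0$ if there is none. Divide this ball into
finitely many pieces with $\mu$-null interfaces, each of mass at most
$\tau_i+\ve'$. Apply \eqref{sob} with a cut-off around each piece, and let
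$\ve'\to0$. This gives
$$
\limsup\frac1T\int_{B(y_i,\rho')}F(w)\le\frac1{2^*}\tau_i^{\frac2{N-2}} .
$$
Combining this with \eqref{low2}, \eqref{out} and $J(u)\le c_+$, we find
$$
\sum_i(1-\tau_i)+\limsup\frac{\cR(2\rho)+\cM}T\le C(c_1^{1+\alpha}+\delta).
$$
Since $\beta_i=0$, the atom of mass $\tau_i$ lies within
$2\rho(1-\tau_i)/\tau_i<\rho$ of $y_i$. Therefore
$\limsup z_0\le C(c_1^{1+\alpha}+\delta)$. This is less than $c_1$ if
$c_1$ and then $\delta$ are small.
\end{proof}

\section{The proof of Theorems \ref{teo1} and \ref{teo2}}\label{S6}

The two preceding sections combine into the following statement.

\begin{teo}\label{teo3}
Assume \eqref{lim}, \eqref{sub} and $\theta>0$, and suppose that $J$
satisfies the Palais-Smale condition for all large $s$. Let $m\ge1$ and
$\ve\in(0,\frac12)$. For every sufficiently large $s$ there are $e_s>0$
and solutions $u_1,\dots,u_m$ of \eqref{P} such that
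$$
|J(u_n)-J_0-ne_s|\le\ve e_s,\qquad n=1,\dots,m .
$$
In particular these solutions are distinct.
\end{teo}

\begin{proof}
Suppose that this fails along a sequence $s\to+\infty$. Passing to a
subsequence, either $\Theta\to0$ or $\Theta$ is bounded below by a
positive number. In the first case Proposition \ref{Pbd} gives the
conclusion with $e_s=E$. In the second case Proposition \ref{Pint} gives
it with $e_s=T/N$, where we use the same $\delta$ for all $n\le m$. Either
way we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{teo1} and \ref{teo2}]
Fix $s$; constants may now depend on it. By \eqref{sub}, bounded
Palais-Smale sequences have convergent subsequences. So it remains to
bound a Palais-Smale sequence $u=u_j$. Testing with $u^-$ and using
$\nu<\la_1$, we see that $u^-$ is bounded. Hence $J(u^+)$ is bounded too.

If $\theta>2$, take $\theta'\in(2,\theta)$. Then
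$$
\theta'J(u^+)-J'(u)u^+\ge\Big(\frac{\theta'}2-1\Big)\norm{u^+}^2
-C\norm{u^+}-C,
$$
so $u^+$ is bounded. This proves Theorem \ref{teo1}.

In the setting of Theorem \ref{teo2} we follow Brezis and Turner
\cite{BT}. Testing with $\phi_1$ and using \eqref{lim} gives
$\int|g(u^+)|\phi_1\le C$. Let $p=\frac{N+1}{N-1}$. Sobolev's inequality
on Whitney cubes, summed with the help of Hardy's inequality, gives
$\int|z|^{2p}\phi_1^{-2/(N-1)}\le C\norm z^{2p}$ on $H^1_0(\Omega)$. Given
$\ve>0$, choose $t_\ve$ with $0<g(t)\le\ve t^p$ for $t>t_\ve$. By
H\"older's inequality,
$$
\int_{\{u>t_\ve\}}g(u)u\le\Big(\int|g(u^+)|\phi_1\Big)^{\frac2{N+1}}
\Big(\ve\int(u^+)^{2p}\phi_1^{-\frac2{N-1}}\Big)^{\frac1p}
\le C\ve^{1/p}\norm{u^+}^2 .
$$
For small $\ve$, testing with $u^+$ now shows that $u^+$ is bounded.
Finally, if $g$ is nondecreasing for large $t$, then
$G(t)\le tg(t)+C$, so $\theta\ge1$.
\end{proof}

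\begin{remark}
For $g(t)=e^t$ and $N=2$, Lemma \ref{LE}(b) gives $E=O(\log^2s)$, so that
$\Theta\to0$. The solutions found here then have energy
$J_0+O(\log^2s)$. Those of \cite{DM} exceed $J_0$ by an amount of order
$s$. Thus the two families are different.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AP} A. Ambrosetti, G. Prodi, On the inversion of some
differentiable mappings with singularities between Banach spaces,
Ann. Mat. Pura Appl. 93 (1972), 231--246.
\bibitem{BC} A. Bahri, J.-M. Coron, On a nonlinear elliptic equation
involving the critical Sobolev exponent: the effect of the topology of the
domain, Comm. Pure Appl. Math. 41 (1988), 253--294.
\bibitem{BGK} H. Berestycki, T. Gallou\"et, O. Kavian, \'Equations de
champs scalaires euclidiens non lin\'eaires dans le plan, C. R. Acad. Sci.
Paris 297 (1983), 307--310.
\bibitem{BL} H. Berestycki, P.-L. Lions, Nonlinear scalar field equations
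I, Arch. Rational Mech. Anal. 82 (1983), 313--345.
\bibitem{BePo} M. Berger, E. Podolak, On the solutions of a nonlinear
Dirichlet problem, Indiana Univ. Math. J. 24 (1975), 837--846.
\bibitem{BT} H. Brezis, R. Turner, On a class of superlinear elliptic
problems, Comm. Partial Differential Equations 2 (1977), 601--614.
\bibitem{BS} F. Brock, A. Solynin, An approach to symmetrization via
polarization, Trans. Amer. Math. Soc. 352 (2000), 1759--1796.
\bibitem{Da} E. N. Dancer, A counterexample to the Lazer-McKenna
conjecture, Nonlinear Anal. 13 (1989), 19--21.
\bibitem{DS} E. N. Dancer, S. Santra, On the superlinear Lazer-McKenna
conjecture: the non-homogeneous case, Adv. Differential Equations 12
(2007), 961--993.
\bibitem{DY1} E. N. Dancer, S. Yan, On the superlinear Lazer-McKenna
conjecture, J. Differential Equations 210 (2005), 317--351.
\bibitem{DY2} E. N. Dancer, S. Yan, On the superlinear Lazer-McKenna
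conjecture, part II, Comm. Partial Differential Equations 30 (2005),
1331--1358.
\bibitem{DY3} E. N. Dancer, S. Yan, The Lazer-McKenna conjecture and a
free boundary problem in two dimensions, J. London Math. Soc. 78 (2008),
639--662.
\bibitem{DM} M. del Pino, C. Mu\~noz, The two-dimensional Lazer-McKenna
conjecture for an exponential nonlinearity, J. Differential Equations 231
(2006), 108--134.
\bibitem{Dr} O. Druet, The critical Lazer-McKenna conjecture in low
dimensions, J. Differential Equations 245 (2008), 2199--2242.
\bibitem{JT1} L. Jeanjean, K. Tanaka, A remark on least energy solutions
in $\R^N$, Proc. Amer. Math. Soc. 131 (2003), 2399--2408.
\bibitem{JT2} L. Jeanjean, K. Tanaka, A note on a mountain pass
characterization of least energy solutions, Adv. Nonlinear Stud. 3 (2003),
445--455.
\bibitem{LM} A. C. Lazer, P. J. McKenna, On the number of solutions of a
nonlinear Dirichlet problem, J. Math. Anal. Appl. 84 (1981), 282--294.
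\bibitem{LYY} G. Li, S. Yan, J. Yang, The Lazer-McKenna conjecture for an
elliptic problem with critical growth, Calc. Var. Partial Differential
Equations 28 (2007), 471--508.
\bibitem{Li} P.-L. Lions, The concentration-compactness principle in the
calculus of variations. The limit case, part 1, Rev. Mat. Iberoamericana 1
(1985), 145--201.
\bibitem{MP1} R. Molle, D. Passaseo, Multiple solutions for a class of
elliptic equations with jumping nonlinearities, Ann. Inst. H. Poincar\'e
Anal. Non Lin\'eaire 27 (2010), 529--553.
\bibitem{MP2} R. Molle, D. Passaseo, Existence and multiplicity of
solutions for elliptic equations with jumping nonlinearities, J. Funct.
Anal. 259 (2010), 2253--2295.
\bibitem{Mo} J. Moser, A sharp form of an inequality by N. Trudinger,
Indiana Univ. Math. J. 20 (1971), 1077--1092.
\bibitem{WZ} X.-J. Wang, X. Zhang, A new minimax principle and application
to the $p$-Laplace equation, arXiv:2509.24268.
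\bibitem{WY} J. Wei, S. Yan, Lazer-McKenna conjecture: the critical case,
J. Funct. Anal. 244 (2007), 639--667.
\bibitem{Z} Y. Zhang, The Lazer-McKenna conjecture for an anisotropic
planar exponential nonlinearity with a singular source, arXiv:2310.11782.
\end{thebibliography}
\end{document}
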